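\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Cx}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\fh}{\mathfrak h}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\tw}{\tilde\omega}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title[Quantum Q-balls]{Existence of quantum Q-balls\\ in two space-time dimensions}
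\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the quantum field theory defined in two space-time dimensions by the equation
\[
\partial_t^2\phi-\partial_x^2\phi+\phi+\lambda\alpha(\nabla V)(\alpha\phi)=0,
\]
where $\phi$ is complex and $V$ is a radial potential of sine-Gordon type with sublinear growth. For small $\alpha,\lambda>0$ we construct the model without cutoffs and examine its mass spectrum in each charge sector. We show that the lowest mass $M_Q$ of charge $Q$ satisfies $M_Q>Q$ and $M_Q/Q\to1$, and that the spectrum is discrete below the decay thresholds. It follows that, at fixed coupling, the model has \emph{infinitely many stable particles}, with unbounded charges. They are the quantum counterparts of Coleman's Q-balls.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Q-balls}
Let $\phi:\R^{1+1}\to\Cx\simeq\R^2$ be a solution of
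\begin{equation}\label{kg}
\partial_t^2\phi-\partial_x^2\phi+\phi+\lambda\alpha(\nabla V)(\alpha\phi)=0,
\end{equation}
where $\alpha,\lambda>0$ and $V\ge0$ is radial with $V(0)=0$. The energy and the charge
\[
\int_\R\tfrac12|\partial_t\phi|^2+\tfrac12|\partial_x\phi|^2+\tfrac12|\phi|^2+\lambda V(\alpha\phi)\,\dd x,\qquad
\int_\R\operatorname{Im}(\overline\phi\,\partial_t\phi)\,\dd x
\]
are conserved. If $V(u)/|u|^2$ takes values smaller than its limit at $u=0$, then \eqref{kg} has localized solutions $\e^{\ii\mu t}f(x)$ with less energy than the same charge spread into small waves. Such solutions were found by Rosen \cite{Ro} and Friedberg, Lee and Sirlin \cite{FLS}, and were named \emph{Q-balls} by Coleman \cite{Co}.

These authors expected Q-balls to survive quantization. A single field would then produce an infinite family of stable particles. This is for example the basis of the dark matter models of \cite{KS}, where the potential flattens at large fields. The evidence comes from semiclassical expansions and numerical approximations, see \cite{Gr,TW,SXZ} and the review \cite{Zh}. Quantum corrections can destabilize Q-balls \cite{Gr,SXZ}.

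The mathematical problem is the following. In a Wightman theory with a $U(1)$ symmetry, let $\cH_Q$ be the subspace of charge $Q$ and $M_Q$ the infimum of the mass operator on $\cH_Q$. One asks if there are \emph{arbitrarily large} $Q$ for which $M_Q$ is an isolated eigenvalue, lying strictly below all decay thresholds.

The rigorous results on particle spectra known to us concern the first few mass shells. For weakly coupled $P(\varphi)_2$ models the one-particle shell was obtained in \cite{GJS}, the two-particle region was analyzed in \cite{SZ,DE,GJ1}, and three-particle bound states in \cite{NdS}. For the massive sine-Gordon model see \cite{FS}, and for a recent result on the lowest mass of the $O(3)$ model see \cite{OA}. The Bethe-Salpeter method used for bound states treats a fixed number of particles and then takes the coupling small. It does not reach $Q\to\infty$ at fixed coupling.

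\subsection{Quantum Q-balls}
We will solve this problem for the following potentials. Fix $0<\gamma<1$ and a non-zero radial function $0\le\theta_0\in C_0^\infty(\{\xi\in\R^2:|\xi|<\frac12\})$. Set $\theta=\theta_0*\theta_0$ and
\begin{equation}\label{V}
V(u)=\int_{\R^2}(1-\cos\xi\cdot u)\,\dd\sigma(\xi),\qquad \dd\sigma(\xi)=|\xi|^{-2-\gamma}\theta(\xi)\,\dd\xi .
\end{equation}
The function $V$ is smooth, radial, and grows like $|u|^\gamma$. It is a superposition of sine-Gordon potentials, as in \cite{AH}. Throughout the paper $0<\alpha\le\alpha_0$ and $0<\lambda\le\lambda_0$, where $\alpha_0,\lambda_0\le1$ are small constants depending only on $\gamma$ and $\theta$.

In Sect.~\ref{s2} we construct the theory with interaction $\lambda:\!V(\alpha\phi)\!:$, without space or ultraviolet cutoff. It satisfies the Wightman axioms and has a unique vacuum and a mass gap. Our results on its spectrum are stated in Sect.~\ref{s5}.

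The first one is the estimate
\[
Q+c\lambda\alpha^2Q^{\gamma/2}\le M_Q\le Q+CQ^{3/5},\qquad Q\ge1 .
\]
Thus the infimum of $M_Q/Q$ is exactly the bare mass $1$, and it is not attained.

The second one is an \emph{HVZ theorem}, valid for all $Q$ at the same coupling. The mass spectrum on $\cH_Q$ is discrete below
\[
\Sigma_Q=\min\Big(M_Q+\tfrac12,\ \min_{0<q<Q}(M_q+M_{Q-q})\Big).
\]

Together they give our main result, Thm.~\ref{main}: \emph{for infinitely many $Q$, the mass $M_Q$ is an isolated eigenvalue of finite multiplicity on $\cH_Q$, and it is strictly smaller than the total mass of any possible decay products.} To our knowledge this is the first proof that Q-balls exist in a quantum field theory. We do not prove that every charge carries a stable particle, and we do not treat polynomial potentials or higher dimensions.

The lower bound on $M_Q$ is proved in Sect.~\ref{s3}. We apply to a state of charge $Q$ the commutation formula of Helffer and Sj\"ostrand \cite{HS} and of the Bakry-\'Emery theory \cite{BGL}, and use that $\Delta V>0$. Wick ordering destroys this positivity at short distances, and no loss can be allowed, since the bound is asymptotically sharp. Lemma~\ref{compare} deals with this point.

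The HVZ theorem is prepared in Sect.~\ref{s4}. We describe states at infinity with an ultrafilter, in the spirit of \cite{GI}. The argument showing that nothing is missed adapts the one used for the Fock property of asymptotic fields in \cite{HK,DG}. The passage from strict subadditivity to bound states follows the pattern of concentration-compactness \cite{Li}.

\subsection{Notation}
In Sects.~\ref{s2} and~\ref{s3} the constants $C,c>0$ depend only on $\gamma$ and $\theta$. We set $\langle u\rangle=(1+|u|^2)^{1/2}$ and
\[
w(u)=\langle\alpha u\rangle^{\gamma-2},\qquad b(t)=1+|t|^{-1/4},\qquad \ell(t)=1+\log_+|t|^{-1}.
\]

\medskip
\noindent{\it Lattices}
\medskip

For $n\ge1$ let $\epsilon=2^{-n}$, $L=2^n$ and $\Lambda=\epsilon\Z/L\Z$. The index $n$ is usually omitted. We write $\int\dd x$ for $\epsilon\sum_{x\in\Lambda}$, $\delta_x$ for $\epsilon^{-1}1_{\{x\}}$, $|x|$ for the distance to $0$, and $\varpi(x)=\e^{|x|/2}$.

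The space $\fh=L^2(\Lambda;\R^2)$ has scalar product $(\cdot|\cdot)$, and $\|\cdot\|_p$ are the $L^p(\Lambda)$ norms. We identify $\fh$ with a space of step functions on one period centered at $0$. Test functions on $\R$ are replaced by their averages over the cells.

Let $\omega=(-\Delta_\Lambda+1)^{1/2}$, where $\Delta_\Lambda$ is the lattice Laplacian. Let $p_s(z)$, $z=(t,x)$, be the heat kernel of $\partial_t^2+\Delta_\Lambda$ on $\R\times\Lambda$, and
\[
\cC(z)=\int_0^\infty\e^{-s}p_s(z)\,\dd s=\frac{\e^{-|t|\omega}}{2\omega}(x).
\]
One has $p_s(0)\le C(s^{-1}+s^{-1/2})$ and $\cC(t,0)\le C\ell(t)$. The operators $\e^{s\Delta_\Lambda}$, $\e^{-t\omega}$ and $\omega^{-1}$ have positive kernels. The exponential moments of the random walk, and then subordination, give
\begin{equation}\label{exp}
\int\e^{s\Delta_\Lambda}(x)\varpi(x)\,\dd x\le2\e^{s/2},\qquad
\int\e^{-t\omega}(x)\varpi(x)\,\dd x\le2\e^{-t/\sqrt2}.
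\end{equation}

\medskip
\noindent{\it Local compactness}
\medskip

We fix $\chi_0\in C_0^\infty(]-2,2[)$ with $0\le\chi_0\le1$ and $\chi_0=1$ on $[-1,1]$. We set $\chi_R(x)=\chi_0(x/R)$, always with $1\le R\le L/4$. We also fix an orthonormal basis $(f_j)$ of $L^2(\R;\R^2)$ contained in $C_0^\infty$.

By the Kolmogorov-Riesz criterion, the union over $n$ of the sets $\{v\in\fh:(v|\omega v)\le1\}$ is precompact in $L^2_{\rm loc}(\R)$. Hence for $\delta,R>0$ there is $N$ such that, for large $n$,
\begin{align}
\|\varpi^{-1}v\|_2^2&\le\delta(v|\omega v)&&\text{if }(f_j|v)=0\text{ for }j\le N,\label{R1}\\
\|v\|_2^2&\le\sum_{j\le N}|(f_j|v)|^2+\delta(v|\omega v)&&\text{if }\operatorname{supp}v\subset[-2R,2R].\label{R2}
\end{align}

\section{Construction of the model}\label{s2}
In this section we construct the model by the Mayer expansion, in the form given by Brydges and Kennedy \cite{BK}. Its use to bound Hessians of effective potentials goes back to \cite{BB}. We need a more precise bound, which retains the decay of $V''$ at large fields.

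\subsection{The potential}
Note that $\int|\xi|\,\dd\sigma(\xi)<\infty$, since $\gamma<1$.

\begin{lemma}\label{pot}
One has $\Delta V(u)\ge c\langle u\rangle^{\gamma-2}$. If $g$ is $C^2$ on the closed unit disc and $a,a'\in\{1,2\}$, then
\[
\Big|\int\xi^a\xi^{a'}g(\xi)\e^{\ii\xi\cdot u}\,\dd\sigma(\xi)\Big|\le C\|g\|_{C^2}\langle u\rangle^{\gamma-2}.
\]
In particular $|V''(u)|\le C\langle u\rangle^{\gamma-2}$.
\end{lemma}
\begin{proof}
The function $\Delta V$ is the Fourier transform of $|\xi|^{-\gamma}\theta(\xi)$. It is therefore a positive multiple of $|u|^{\gamma-2}*\hat\theta_0^{\,2}$, which gives the lower bound.

For the upper bound we may assume $|u|\ge1$ and split the integral smoothly at $|\xi|\sim|u|^{-1}$. The inner part is $O(|u|^{\gamma-2})$. Two integrations by parts bound the outer part by $C|u|^{-2}\int_{|\xi|>1/|u|}|\xi|^{-2-\gamma}\dd\xi$, which is of the same order.
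\end{proof}

The Wick ordered potential on the lattice is
\[
:\!V(\alpha u)\!:\ =\int\big(1-\e^{\alpha^2|\xi|^2\cC(0)/2}\cos(\alpha\xi\cdot u)\big)\,\dd\sigma(\xi).
\]
For fixed $n$ it is smooth, Lipschitz and bounded below.

\subsection{Mayer expansion}
Let $\eta$ be a centered Gaussian field with two independent components of covariance $\cD$. We need two cases:
\begin{enumerate}
\item[(F)] $\cD(z,z')=\cC(z-z')$, $I_T=[-T,T]$ and $d(z)=0$;
\item[(D)] $\cD(z,z')=\cC(t-t',x-x')-\cC(t+t',x-x')$ for $t,t'\ge0$, $I_T=[0,T]$ and $d(z)=\cC(2t,0)$.
\end{enumerate}
In both cases $d(z)=\cC(0)-\cD(z,z)$. For a bounded $\R^2$-valued function $u$ set
\[
\cW_T(u)=-\log\EE\exp\Big(-\lambda\int_{I_T\times\Lambda}:\!V(\alpha u(z)+\alpha\eta(z))\!:\dd z\Big).
\]
Its Mayer series is
\begin{equation}\label{mayer}
\cW_T(u)-\cW_T(0)=\sum_{k\ge1}\frac{\lambda^k}{k!}\int\Big(1-\cos\sum_{j=1}^k\alpha\xi_j\cdot u(z_j)\Big)\Gamma_k\prod_{j=1}^k\dd\sigma(\xi_j)\dd z_j,
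\end{equation}
where $z_j\in I_T\times\Lambda$ and
\[
\Gamma_k=\prod_{j=1}^k\e^{\alpha^2\xi_j\cdot\xi_j\,d(z_j)/2}\sum_{\mathsf G}\prod_{ij\in\mathsf G}\big(\e^{-\alpha^2\xi_i\cdot\xi_j\cD(z_i,z_j)}-1\big).
\]
The sum runs over the connected graphs on $\{1,\dots,k\}$. The function $\Gamma_k$ is entire in the $\xi_j$. For $k\ge2$ it vanishes when one of the $\xi_j$ does.

\begin{lemma}\label{tree}
Let $\xi_j\in\Cx^2$ with $|\xi_j|\le2$, at most two of them being non-real. Then
\begin{equation}\label{treeb}
|\Gamma_k|\le C^k\prod_{j}b(t_j)\sum_{\mathsf T}\prod_{ij\in\mathsf T}|\xi_i||\xi_j|K(z_i-z_j),
\end{equation}
where $\mathsf T$ runs over the trees on $\{1,\dots,k\}$ and $K=\int_0^\infty b(s)\e^{-s}p_s\,\dd s$. In case {\rm(F)} the factors $b(t_j)$ can be omitted. Moreover
\begin{equation}\label{Kint}
\sup_z\int K(z-z')\varpi(x-x')b(t')\,\dd z'\le C.
\end{equation}
\end{lemma}
\begin{proof}
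The tree identity of \cite{BK} states that if $v_{ij}=\int_0^\infty\dot v_{ij}(s)\dd s$, then
\[
\sum_{\mathsf G}\prod_{ij\in\mathsf G}(\e^{-v_{ij}}-1)=\sum_{\mathsf T}\int\prod_{l\in\mathsf T}\big(-\dot v_l(s_l)\,\dd s_l\big)\exp\Big(-\sum_{i<j}\int_{s(i,j)}^\infty\dot v_{ij}(s)\,\dd s\Big).
\]
Here $s_l\in[0,\infty[$, and $s(i,j)$ is the largest $s_l$ on the path of $\mathsf T$ joining $i$ to $j$.

We take $\dot v_{ij}(s)=\alpha^2\xi_i\cdot\xi_j\,\dot\cD_s(z_i,z_j)$, where $\dot\cD_s$ is $\e^{-s}$ times the free or Dirichlet heat kernel. This kernel is positive definite, and $0\le\dot\cD_s(z,z')\le\e^{-s}p_s(z-z')\le\e^{-s}p_s(0)$.

The pairs with $s(i,j)<s$ are those lying in the same component $X$ of the forest $\{l:s_l<s\}$. Separating the real and imaginary parts of the $\xi_j$ and using positive definiteness, we get for $|X|\ge2$
\[
-\operatorname{Re}\sum_{i<j\in X}\dot v_{ij}(s)\le\alpha^2(8+2|X|)\e^{-s}p_s(0)\le12\alpha^2(|X|-1)\e^{-s}p_s(0).
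\]
The sum of the numbers $|X|-1$ is the number of edges with $s_l<s$. The exponential is therefore bounded by $\prod_l\e^{C\alpha^2\ell(s_l)}\le\prod_lCb(s_l)$, for $\alpha_0$ small. Likewise $\e^{2\alpha^2d(z)}\le Cb(t)$. This proves \eqref{treeb}.

The convolution of $|t|^{-1/4}$ with the heat kernel on $\R$ is $O(s^{-1/8})$. Together with \eqref{exp} this gives \eqref{Kint}.
\end{proof}

There are $k^{k-2}$ trees, and for $k\ge2$ each vertex carries a factor $|\xi_j|$. Integrating from the leaves with \eqref{Kint}, we see that for $\lambda_0$ small the series \eqref{mayer} and its derivatives in $u$ converge absolutely. For $u\in L^1\cap L^\infty$ the convergence is uniform in $T$ and $n$. The identity \eqref{mayer} is the usual one if $\sigma$ is restricted to $|\xi|>\delta$, and it follows in general by letting $\delta\to0$. We denote by $\cW(u)$ the limit of \eqref{mayer} as $T\to\infty$.

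\subsection{Cutoff Hamiltonians}
Consider on $L^2(\fh,\dd\varphi)$ the Schr\"odinger operator
\begin{equation}\label{schr}
-\tfrac12\Delta_\varphi+\tfrac12(\varphi|\omega^2\varphi)+\lambda\int:\!V(\alpha\varphi(x))\!:\dd x .
\end{equation}
It has compact resolvent and a unique positive normalized ground state $\e^{-S}$. For $h\in\fh$ or $\fh_\Cx$ we write $h_t=\e^{-t\omega}h$.

Apply the semigroup of \eqref{schr} to the free ground state, use the Feynman-Kac formula, and let the time tend to infinity. This gives, with $\cW$ taken in case (D),
\[
S(\varphi)=\tfrac12(\varphi|\omega\varphi)+U(\varphi)+{\rm const},\qquad U(\varphi)=\cW\big((t,x)\mapsto\varphi_t(x)\big).
\]
For fixed $n$ all derivatives of $U$ of positive order are bounded. We denote by $\nabla$ the gradient on $\fh$, by $\nabla_v$ the derivative along $v$, and by $W(\varphi)$ the Hessian of $U$.

\begin{proposition}\label{hess}
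The following bounds hold uniformly in $n$ and $\varphi$.
\begin{enumerate}
\item $\|\nabla U\|_\infty\le C\lambda$.
\item The kernel of $W$ satisfies $|W(x,y)|\le\lambda\varkappa(x-y)$, where $\varkappa$ is even, independent of $\varphi$, and $\int\varkappa\varpi\,\dd x\le C$.
\item For $h\in\fh_\Cx$, with integrals over $z=(t,x)\in\R^+\times\Lambda$,
\begin{multline*}
\Big|(h|Wh)-\lambda\alpha^2\int\overline{h_t(x)}\cdot V''(\alpha\varphi_t(x))h_t(x)\,\dd z\Big|\\
\le C\lambda\alpha^2(\alpha^2+\lambda)\int b(t)w(\varphi_t(x))|h_t(x)|^2\,\dd z .
\end{multline*}
\end{enumerate}
\end{proposition}
\begin{proof}
To get (1) and (2) we differentiate \eqref{mayer} once or twice, root each tree at a differentiated vertex, and use \eqref{treeb}, \eqref{Kint} and \eqref{exp}. In (2) the weight $\varpi$ is distributed along the path joining the two differentiated vertices.

Let us prove (3). Write $u(z)=\varphi_t(x)$ and $h(z)=h_t(x)$. Since $\Gamma_k$ is even in $(\xi_1,\dots,\xi_k)$, the quantity $(h|Wh)$ equals
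\[
\alpha^2\sum_{k\ge1}\frac{\lambda^k}{k!}\sum_{i,j=1}^k\int\big(\xi_i\cdot\overline{h(z_i)}\big)\big(\xi_j\cdot h(z_j)\big)\e^{\ii\alpha\sum_l\xi_l\cdot u(z_l)}\,\Gamma_k\prod_l\dd\sigma(\xi_l)\dd z_l .
\]
For $k=1$, replacing $\Gamma_1$ by $1$ gives the main term. We have
\[
\|\Gamma_1-1\|_{C^2}\le C\alpha^2\ell(t)\e^{C\alpha^2\ell(t)}\le C\alpha^2b(t),
\]
so Lemma~\ref{pot} bounds the difference as required.

Let $k\ge2$. If $i=j$ we integrate first in $\xi_i$. Lemma~\ref{pot} gives a factor $w(u(z_i))$, and the derivatives of $\Gamma_k$ are bounded by Cauchy's inequalities and \eqref{treeb}.

If $i\ne j$, we use that $\Gamma_k$ vanishes for $\xi_i=0$ and for $\xi_j=0$. By Taylor's formula $\Gamma_k=\sum_{a,a'}\xi_i^a\xi_j^{a'}g_{aa'}$, and the derivatives of $g_{aa'}$ in $\xi_i,\xi_j$ are bounded in the same way. Lemma~\ref{pot}, applied in both variables, gives a factor $w(u(z_i))w(u(z_j))$. Since $w\le1$, the product of this factor with $|h(z_i)||h(z_j)|$ is at most
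\[
\tfrac12w(u(z_i))|h(z_i)|^2+\tfrac12w(u(z_j))|h(z_j)|^2 .
\]
We integrate the other variables along the tree. The term of order $k$ is then bounded by $\alpha^2(C\lambda)^k\int b(t)w(u(z))|h(z)|^2\dd z$, and we can sum over $k\ge2$.
\end{proof}

We pass to the ground state representation. Let $\dd\nu=\e^{-2S}\dd\varphi$, with expectation $\EE$. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the scalar product and norm of both $L^2(\nu)$ and $L^2(\nu;\fh_\Cx)$. After subtraction of its lowest eigenvalue, \eqref{schr} becomes
\[
H=\tfrac12\nabla^*\nabla,\qquad \nabla_v^*=-\nabla_v+2\nabla_vS,
\]
with quadratic form $\cE(F)=\frac12\|\nabla F\|^2$. The Hessian of $S$ is $\tw=\omega+W$. For $\lambda_0$ small, $\tw\ge\frac12\omega\ge\frac12$. The commutation formula mentioned in the introduction is
\begin{equation}\label{bochner}
\nabla H=H^{(1)}\nabla,\qquad H^{(1)}:=H\otimes1+\tw\ \text{ on }L^2(\nu;\fh_\Cx).
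\end{equation}
It implies that $H\ge\frac12$ on the orthogonal complement of the constants.

For $v\in\fh$ and $\tilde v=(2\omega)^{-1}v$, integration by parts gives
\begin{equation}\label{ibp}
\EE[(v|\varphi)F]=\EE[\nabla_{\tilde v}F]-2\EE[F\nabla_{\tilde v}U],\qquad|\nabla_{\tilde v}U|\le C\lambda\|v\|_1 .
\end{equation}
Taking $(v|\varphi)|F|^2$ in place of $F$ and using the Cauchy-Schwarz inequality, we obtain
\begin{equation}\label{field}
\|(v|\varphi)F\|^2\le C(\|v\|_1+\|v\|_2)^2\big(\|F\|^2+\cE(F)\big).
\end{equation}

For a $C^1$ function $A$ on $\fh$ we set $\nn A=\sup_\varphi\big(|A|+\|\varpi\nabla A\|_2\big)$.

\begin{lemma}\label{loc}
One has $\nn{\e^{-tH}A}\le2\nn A$ and $\|\varpi^{-1}\nabla\e^{-tH}B\|\le2\|\varpi^{-1}\nabla B\|$. Moreover
\begin{align}
\big|\EE[AB]-\EE[A]\,\EE[B]\big|&\le2\nn A\;\EE\|\varpi^{-1}\nabla B\|_2,\label{cov}\\
\big\|\e^{-tH}(AB)-(\e^{-tH}A)(\e^{-tH}B)\big\|&\le4\nn A\;\|\varpi^{-1}\nabla B\|.\label{prod}
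\end{align}
\end{lemma}
\begin{proof}
The semigroup $\e^{-tH}$ is that of the diffusion $\dd X=-\nabla S(X)\dd t+\dd\mathsf w$, where $\mathsf w$ is a Brownian motion in $\fh$. The derivative $J_t$ of its flow solves $\dot J=-\tw(X_t)J$.

By \eqref{exp}, Prop.~\ref{hess}(2), Duhamel's formula and Gronwall's inequality, the operators $\varpi^{\pm1}J_t\varpi^{\mp1}$ have norm at most $2\e^{-t/2}$ for $\lambda_0$ small. Hence, pointwise in $\varphi$,
\[
\|\varpi^{\pm1}\nabla\e^{-tH}F\|_2\le2\e^{-t/2}\,\e^{-tH}\big(\|\varpi^{\pm1}\nabla F\|_2\big).
\]
This gives the first two bounds. The differences in \eqref{cov} and \eqref{prod} are respectively equal to
\[
\frac12\int_0^\infty\EE\big[\nabla\e^{-sH}A\cdot\nabla B\big]\dd s,\qquad
\int_0^t\e^{-(t-s)H}\big(\nabla\e^{-sH}A\cdot\nabla\e^{-sH}B\big)\dd s,
\]
where the dot is the bilinear pairing on $\fh_\Cx$. The same estimate bounds them.
\end{proof}

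We denote by $\tau_x$ the translations. The triangle inequality gives
\begin{equation}\label{transl}
\|\varpi^{-1}\nabla\tau_xA\|_2\le\e^{-|x|/2}\nn A .
\end{equation}

\subsection{Removal of the cutoffs}
Let $\phi(t,x)$ be the stationary process with semigroup $\e^{-tH}$.

\begin{theorem}\label{os}
As $n\to\infty$, the finite dimensional distributions and moments of $\phi$ converge to those of a Euclidean invariant and $O(2)$ invariant random field on $\R^2$. Its moments are the Schwinger functions of a Wightman theory. The vacuum $\Omega$ is unique, and the Hamiltonian $\mathbf H$ satisfies $\mathbf H\ge\frac12$ on $\Omega^\perp$.
\end{theorem}
\begin{proof}
Let $f$ be a real test function on $\R^2$, or a finite sum $\sum\delta_{t_j}\otimes g_j$ with $g_j\in C_0^\infty$. The Feynman-Kac formula and a Cameron-Martin shift give, with $\cW$ taken in case (F),
\[
\log\EE\,\e^{\phi(f)}=\tfrac12(f|\cC f)-\cW(\cC f).
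\]
Using $1-\cos y\le y^2/2$ in \eqref{mayer}, we get $|\cW(u)|\le C\lambda\|u\|_{L^2}^2$. Hence
\begin{equation}\label{gauss}
\EE\,\e^{\phi(f)}\le\e^{(f|\cC f)} .
\end{equation}

As $n\to\infty$, the kernels $\cC$ and $K$ converge for $t\ne0$ to their analogs on $\R^2$, and $\cC f$ converges pointwise and in $L^1$. The integrands in \eqref{mayer} converge almost everywhere. They are dominated by $\sum_j|\xi_j||u(z_j)|$ times the right hand side of \eqref{treeb}, and these majorants converge together with their integrals. So $\cW(\cC f)$ converges to the same series written on $\R^2$, which is Euclidean and $O(2)$ invariant.

By \eqref{gauss} and Minlos' theorem we obtain a measure on $\mathcal S'(\R^2;\R^2)$ with Gaussian moment bounds, for which the sharp time fields exist. Reflection positivity, and clustering in time at the rate $\frac12$, hold for each $n$ and pass to the limit. The reconstruction theorem \cite{OS}, \cite[Chap.~6 and 19]{GJ2} completes the proof.
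\end{proof}

We denote by $\cH$ the Hilbert space of this theory. It is spanned by the vectors associated with finite products of sharp time exponentials. The scalar products of these vectors are the limits of the scalar products of the functions
\begin{equation}\label{osvec}
\e^{\ii(g_0|\varphi)}\e^{-t_1H}\e^{\ii(g_1|\varphi)}\cdots\e^{-t_kH}\e^{\ii(g_k|\varphi)},\qquad g_j\in C_0^\infty(\R;\R^2).
\end{equation}

A function $F$ has \emph{charge} $Q$ if $F(\e^{\ii\vartheta}\varphi)=\e^{\ii Q\vartheta}F(\varphi)$ for all $\vartheta\in\R$. Correspondingly $\cH=\bigoplus_{Q\in\Z}\cH_Q$. By Poincar\'e invariance and the mass gap, we have for $Q\ne0$
\begin{equation}\label{wigner}
\cH_Q\simeq L^2(\R,\dd p;\mathfrak m_Q),\qquad\mathbf H=(p^2+\mathbf M^2)^{1/2},
\end{equation}
where $p$ is the momentum and the \emph{mass operator} $\mathbf M$ acts on $\mathfrak m_Q$. We set $M_Q=\inf\sigma(\mathbf M|_{\mathfrak m_Q})$. Multiplicities of eigenvalues of $\mathbf M$ are counted in $\mathfrak m_Q$.

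\section{Ground state energies at fixed charge}\label{s3}
Let $E_Q^n$ be the lowest eigenvalue of $H$ on functions of charge $Q$. Clearly $E^n_0=0$ and $E^n_{-Q}=E^n_Q$. This section is devoted to the following estimates.

\begin{proposition}\label{energies}
Let $Q\ge1$. For $n$ large enough,
\begin{align}
E_Q^n&\le Q+CQ^{3/5},\label{upper}\\
E_Q^n&\ge E_{Q-1}^n+1+c\lambda\alpha^2Q^{\gamma/2-1}.\label{lower}
\end{align}
\end{proposition}

\subsection{Upper bound}
Let $f=\chi_R/\|\chi_R\|_2$ with $R=Q^{1/5}$, and $Z=\int f(\varphi^1+\ii\varphi^2)\,\dd x$. The function $Z^Q$ has charge $Q$, and $\cE(Z^Q)=Q^2\EE|Z|^{2Q-2}$. Hence
\[
E_Q^n\le Q^2/y^2,\qquad y^2:=\EE|Z|^{2Q}/\EE|Z|^{2Q-2}.
\]
Let $a=(f|\omega^{-1}f)$. Applying \eqref{ibp} to the two components of $Z$, we get
\[
\EE|Z|^{2Q}\ge Qa\,\EE|Z|^{2Q-2}-C\lambda\|f\|_1\EE|Z|^{2Q-1}.
\]
The Cauchy-Schwarz inequality gives $y^2\ge Qa-C\lambda R^{1/2}y$, hence $y\ge(Qa)^{1/2}-C\lambda R^{1/2}$. Also $a^{-1}\le(f|\omega f)\le1+CR^{-2}$. For $\lambda_0$ small we obtain
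\[
E_Q^n\le Q(1+CR^{-2})\big(1+C(R/Q)^{1/2}\big),
\]
which is \eqref{upper}.

\subsection{Positivity of the Hessian}
For $g\in\Cx^2$ set $g^\pm=(g^1\mp\ii g^2)/\sqrt2$, so that
\[
|g^+|^2+|g^-|^2=|g|^2,\qquad|g^+|^2-|g^-|^2=2\operatorname{Im}(\overline{g^1}g^2).
\]
Let $F$ be in the form domain of $H$ and $G=\nabla F$. We introduce
\[
\cT=\langle G,(\omega-1)G\rangle+\|G^-\|^2,\qquad I(t)=\EE\int w(\varphi_t(x))|G_t(x)|^2\,\dd x .
\]
The error in Prop.~\ref{hess}(3) exceeds the main term for small $t$. The next lemma controls this region by the region $t\ge1$. It is false for general vector fields $G$, and its proof uses that $G$ is a gradient.

\begin{lemma}\label{compare}
For $0<t\le1\le s\le2$ one has $I(t)\le C\ell(t)\big(I(s)+\cT\big)$.
\end{lemma}
\begin{proof}
By density we may assume that $F\in C_0^\infty(\fh)$. Set $m_r=\e^{-r(\omega-1)}$ and
\[
g=\omega^{-1}m_sG,\qquad g'=\omega^{-1}(m_t-m_s)G .
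\]
Since $(1-m_r)^2+(1-\omega^{-1})^2\le C(\omega-1)$ for $0\le r\le2$, we have
\begin{equation}\label{kin}
\|g-\e^tG_t\|^2+\|g-\e^sG_s\|^2+\|g'\|^2+\|g^-\|^2\le C\cT .
\end{equation}

Fix $x\in\Lambda$, and write $g,g'$ for $g(x),g'(x)$. Put
\[
u=\e^s\varphi_s(x),\quad\zeta=\e^t\varphi_t(x)-u,\quad D=1+|u|^2+|\zeta|^2,\quad\rho=|\zeta|^2/D .
\]
We will prove that
\begin{equation}\label{key}
\EE\big[\rho|g|^2\big]\le C\ell(t)\,\EE\big[D^{-1}|g|^2+|g^-|^2+|g'|^2\big].
\end{equation}
This implies the lemma. Indeed, if $|\zeta|\le\frac12\langle u\rangle$ then $w(u+\zeta)\le Cw(u)$, and otherwise $\rho\ge\frac15$. So $w(u+\zeta)\le C(w(u)+\rho)$. Moreover $D^{-1}\le w(u)\le1$, and $w(\e^rv)$ is comparable to $w(v)$ for $0\le r\le2$. It remains to integrate \eqref{key} over $x$ and use \eqref{kin}.

Let $e_1,e_2$ be the canonical basis of $\R^2$, and
\[
h_a=\omega^{-1}m_s\delta_x\,e_a,\qquad k_a=\omega^{-1}(m_t-m_s)\delta_x\,e_a .
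\]
Then $g^a=\nabla_{h_a}F$ and $g'^a=\nabla_{k_a}F$. These vectors have bounded $L^1$ norms, so by Prop.~\ref{hess}(1)
\[
\nabla_{h_a}S=u^a+O(1),\qquad\nabla_{k_a}S=\zeta^a+O(1).
\]
The derivatives of $u$ and $\zeta$ along $h_a$ and $k_a$ are combinations, with bounded coefficients, of numbers $\cC(r,0)$. Here $r\ge1$, except in $\nabla_{k_a}\zeta$, where $r=2t$ also occurs. They are therefore $O(1)$, except for $\nabla_{k_a}\zeta=O(\ell(t))$. Consequently
\[
\Theta:=\sum_a\nabla_{k_a}^*(\zeta^a/D)=2\rho+O\big(|\zeta|/D+\ell(t)/D\big).
\]
Since $|\zeta|/D=\rho^{1/2}D^{-1/2}$ and $|u||\zeta|/D\le\rho^{1/2}$, we obtain
\begin{equation}\label{theta}
\rho-C\ell(t)D^{-1}\le\Theta\le C\ell(t),\qquad|\nabla_{h_{a'}}^*(\zeta^a/D)|\le C(\rho+D^{-1})^{1/2}.
\end{equation}

Consider now the two-form $\beta(v,v')=2\operatorname{Im}(\overline{\nabla_vF}\,\nabla_{v'}F)$ on $\fh$. It is a multiple of $\dd\overline F\wedge\dd F$, hence closed:
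\[
\nabla_{k_a}\beta(h_1,h_2)+\nabla_{h_1}\beta(h_2,k_a)+\nabla_{h_2}\beta(k_a,h_1)=0 .
\]
We multiply this identity by $\zeta^a/D$, sum over $a$, and integrate by parts with respect to $\nu$. We have $\beta(h_1,h_2)=|g^+|^2-|g^-|^2$ and $|\beta(h_{a'},k_a)|\le2|g||g'|$. By \eqref{theta} it follows that
\[
\EE\big[\Theta(|g^+|^2-|g^-|^2)\big]\le C\,\EE\big[(\rho+D^{-1})^{1/2}|g||g'|\big].
\]
Using the bounds on $\Theta$ and $\rho\le1$, we get
\[
\EE\big[\rho|g|^2\big]\le C\ell(t)\,\EE\big[D^{-1}|g|^2+|g^-|^2\big]+\tfrac12\EE\big[\rho|g|^2\big]+C\,\EE|g'|^2 .
\]
This proves \eqref{key}.
\end{proof}

\begin{lemma}\label{positive}
One has $\cT+\langle G,WG\rangle\ge\frac12\cT+c\lambda\alpha^2\int_1^2I(s)\,\dd s$.
\end{lemma}
\begin{proof}
The traceless part of the symmetric matrix $V''$ exchanges the two components $g^\pm$. By Lemma~\ref{pot}, for $g\in\Cx^2$,
\[
\overline g\cdot V''(\alpha u)g\ge\tfrac12\Delta V(\alpha u)|g|^2-Cw(u)|g^+||g^-|\ge cw(u)|g|^2-C|g^-|^2 .
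\]
Since $\int_0^\infty\|G_t^-\|^2\dd t\le\cT$, Prop.~\ref{hess}(3) gives
\[
\langle G,WG\rangle\ge\lambda\alpha^2\Big(c\int_0^\infty I\,\dd t-C\cT-C(\alpha^2+\lambda)\int_0^\infty bI\,\dd t\Big).
\]
The function $b\ell$ is integrable on $[0,1]$, and $b\le2$ on $[1,\infty[$. Lemma~\ref{compare} therefore yields $\int_0^\infty bI\,\dd t\le C(\int_1^\infty I\,\dd t+\cT)$. It suffices now to take $\alpha_0,\lambda_0$ small.
\end{proof}

\subsection{Lower bound}
Let $F$ be an eigenfunction of charge $Q\ge1$ with eigenvalue $E_Q^n$, and $G=\nabla F\ne0$. The components $G^\pm(x)$ have charges $Q\mp1$. By \eqref{bochner},
\begin{equation}\label{ladder}
\begin{split}
E_Q^n\|G\|^2&=\langle G,HG\rangle+\langle G,\tw G\rangle\\
&\ge E_{Q-1}^n\|G^+\|^2+E_{Q+1}^n\|G^-\|^2+\langle G,\tw G\rangle .
\end{split}
\end{equation}
In particular $E_Q^n\ge\min(E_{Q-1}^n,E_{Q+1}^n)+\frac12$.

We claim that $E_Q^n\ge E_{Q-1}^n+\frac12$ for all $Q\ge1$. If this fails for some $Q$, then $E_{Q+1}^n\le E_Q^n-\frac12$, so it fails for $Q+1$ too. Iterating, we get $E_q^n\to-\infty$ as $q\to\infty$, which is absurd.

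Thus $E_{Q+1}^n\ge E_{Q-1}^n+1$, and \eqref{ladder} and Lemma~\ref{positive} give
\begin{equation}\label{ladder2}
(E_Q^n-E_{Q-1}^n-1)\|G\|^2\ge\cT+\langle G,WG\rangle\ge\tfrac12\cT+c\lambda\alpha^2\int_1^2I(s)\,\dd s .
\end{equation}
If $\cT\ge\frac18\|G\|^2$, this implies \eqref{lower}.

Otherwise, let $1\le s\le2$. We have $\|\e^sG_s-G\|^2\le2\cT$, hence $\|G_s\|\ge c\|G\|$. By \eqref{field}, \eqref{ladder} and \eqref{upper},
\[
\EE\int|\varphi_s(x)|^2|G_s(x)|^2\dd x\le C\big(\|G\|^2+\langle G,HG\rangle\big)\le CQ\|G\|^2 .
\]
Now $w(u)\ge(1+|u|^2)^{\gamma/2-1}$, and the right hand side is a convex function of $|u|^2$. Jensen's inequality for the probability measure $\|G_s\|^{-2}|G_s(x)|^2\dd x\,\dd\nu$ gives $I(s)\ge cQ^{\gamma/2-1}\|G\|^2$. Inserting this in \eqref{ladder2} we obtain \eqref{lower}. The proof of Prop.~\ref{energies} is complete. \qed

\section{States at infinity}\label{s4}
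We now relate the low lying eigenvectors of the cutoff Hamiltonians to vectors of $\cH$. From here on, constants may depend on $\alpha$, $\lambda$, the charge, the energy and the sequences under consideration. They do not depend on $n$ or $R$.

\subsection{Sequences of finite energy}
We fix a free ultrafilter $\cU$ on $\mathbb N$, and write $\lim_\cU$ for the limit in $n$ along $\cU$. Set $E_Q=\lim_\cU E_Q^n$ and, for $Q\ge1$,
\[
\Sigma_Q=\min\Big(E_Q+\tfrac12,\ \min_{0<q<Q}(E_q+E_{Q-q})\Big).
\]
We will see in Thm.~\ref{masses} that $E_Q=M_Q$, so this agrees with the notation of the introduction.

The bounded sequences $\Phi=(\Phi_n)$, $\Phi_n\in L^2(\nu_n)$, form a Hilbert space for the scalar product $\lim_\cU\langle\Phi_n,\Phi_n'\rangle$, after division by the null sequences. We say that $\Phi$ has \emph{finite energy} if $\cE(\Phi_n)$ is also bounded. Let $\cK$ be the closure of the set of such sequences.

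Since $\|(1-\e^{-tH})F\|^2\le t\cE(F)$, the operators $\e^{-tH_n}$ induce on $\cK$ a strongly continuous selfadjoint semigroup $\e^{-t\hat H}$. For finite energy sequences,
\begin{equation}\label{lsc}
\|\hat H^{1/2}\Phi\|^2\le\lim\nolimits_\cU\cE(\Phi_n).
\end{equation}
By the Stone-Weierstrass theorem, $g(\hat H)\Phi$ is the class of $(g(H_n)\Phi_n)$ if $g$ is continuous with compact support.

Since $E^n_q\ge|q|/2$, the space $\cK$ is the direct sum of its charge sectors. We have $\hat H\ge E_{|q|}$ in the sector of charge $q$, and $\hat H\ge\frac12$ on $1^\perp$.

We need two classes of finite energy sequences:
\[
\cA=\{A:\ \sup\nolimits_n\nn{A_n}<\infty\},\qquad
\cB=\{B\text{ of finite energy}:\ \lim\nolimits_\cU\|\varpi^{-1}\nabla B_n\|=0\}.
\]
The class $\cA$ is an algebra. Both classes contain $1$. They are invariant under the charge projections and, by Lemma~\ref{loc}, under $\e^{-tH}$. We denote by $\cK_\infty$ the closure of $\cB$ in $\cK$. Its elements are states whose excitations have all gone to infinity.

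\begin{lemma}\label{cyclic}
The exponentials $\e^{\ii(g|\varphi)}$, $g\in C_0^\infty(\R;\R^2)$, are total in the closure of $\cA$. This closure is identified with $\cH$, and $\hat H$ restricted to it with $\mathbf H$.
\end{lemma}
\begin{proof}
The functions \eqref{osvec} belong to $\cA$, so the second statement follows from the first.

Let $A\in\cA$ and $\delta>0$. Take $N$ as in \eqref{R1}, and set $y=((f_j|\varphi))_{j\le N}$ and $a_n(y)=\EE[A_n|y]$. The conditional measures given $y$ are log-concave, with Hessian $2\tw\ge\omega$. The Brascamp-Lieb inequality \cite{BL} bounds the conditional variance of a function $F$ by the conditional expectation of
\[
\sup\{|\nabla_vF|^2/(v|\omega v):\ v\ne0,\ (f_j|v)=0\text{ for }j\le N\}.
\]
By \eqref{R1} we get $\|A_n-a_n(y)\|^2\le\delta\nn{A_n}^2$.

For large $n$ choose $v_j$ in the span of the cell averages of $f_1,\dots,f_N$, with $(f_i|v_j)=\delta_{ij}$. The norms $\|\tw v_j\|_2$ are bounded in $n$. One has
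\[
\partial_ja_n=\EE[\nabla_{v_j}A_n|y]-2\operatorname{Cov}(A_n,\nabla_{v_j}S\,|\,y).
\]
By the same inequality this is bounded uniformly in $n$ and $y$. So $a_n$ converges along $\cU$, locally uniformly, to a bounded continuous function. The law of $y$ converges by Thm.~\ref{os}, and trigonometric polynomials are dense in the $L^2$ space of the limit law. Since $\delta$ is arbitrary, the lemma follows.
\end{proof}

We will also need two commutator estimates.

\begin{lemma}\label{comm}
Uniformly in $\varphi$, the operator $[\tw,\chi_R]$ on $\fh$ has norm at most $C/R$. If $G\in L^2(\nu;\fh_\Cx)$ and $\EE[\overline{G(x)}\cdot G(y)]$ depends only on $x-y$, then
\[
\|[\tw,\chi_R]G\|^2\le CR^{-1}\EE|G(0)|^2 .
\]
\end{lemma}
\begin{proof}
The symbol of $\omega$ is Lipschitz with constant $1$, so $\|[\omega,\e^{\ii\kappa x}]\|\le|\kappa|$. Expanding $\chi_R$ in a Fourier series gives $\|[\omega,\chi_R]\|\le C/R$. The same property and Plancherel's formula give $\|[\omega,\chi_R]\e^{\ii\kappa x}\|_2^2\le C/R$. In the second statement the Fourier modes of $G$ are orthogonal in $L^2(\nu;\Cx^2)$, so we can sum over them.

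The kernel of $[W,\chi_R]$ is bounded by $\varkappa(x-y)|\chi_R(x)-\chi_R(y)|$. The Schur test gives the first bound for $W$. The Cauchy-Schwarz inequality gives the second, because
\[
\iint\varkappa(x-y)|\chi_R(x)-\chi_R(y)|^2\,\dd x\,\dd y\le C/R .\qedhere
\]
\end{proof}

\subsection{Factorization}

\begin{proposition}\label{factor}
The map $A\otimes B\mapsto AB$, for $A\in\cA$ and $B\in\cB$, extends to a unitary operator from $\cH\otimes\cK_\infty$ onto $\cK$. In this identification the charge is additive and
\[
\hat H=\mathbf H\otimes1+1\otimes\hat H|_{\cK_\infty}.
\]
\end{proposition}
\begin{proof}
If $B,B'\in\cB$, then $\lim_\cU\EE\|\varpi^{-1}\nabla(\overline{B_n}B_n')\|_2=0$. By \eqref{cov} the map is therefore isometric, and by \eqref{prod} it intertwines the semigroups. It clearly adds the charges. Its range $\cM$ is a closed subspace which reduces $\hat H$.

Assume that $\cM^\perp=\cK\ominus\cM$ is not $\{0\}$. Let $E_*$ be the bottom of the spectrum of $\hat H$ on $\cM^\perp$, and let $\mathcal S\subset\cM^\perp$ be the spectral subspace for $[E_*,E_*+\frac14]$.

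We represent each $\Phi\in\mathcal S$ by a sequence whose spectral supports for $H_n$ are uniformly bounded, and we set $G_n=\nabla\Phi_n$. By \eqref{bochner}, $\langle G_n,H^{(1)}G_n\rangle$ is bounded. The quantity
\[
\mathsf N(\Phi)=\lim_{R\to\infty}\lim\nolimits_\cU\|\chi_RG_n\|=\sup_R\lim\nolimits_\cU\|\chi_RG_n\|
\]
does not depend on the choice of such a sequence, and it is a bounded seminorm on $\mathcal S$. We will show that it vanishes. This implies $\mathcal S\subset\cK_\infty\subset\cM$, which is a contradiction.

\medskip
{\it Step 1.} We claim that for $h\in C_0^\infty(\R;\R^2)$ the finite energy sequence $\nabla_h\Phi$ belongs to $\cM^\perp$. By Lemma~\ref{cyclic} it suffices to test it against $AB$, with $A=\e^{\ii(g|\varphi)}$ and $B\in\cB$. Setting $X=(\omega h|\varphi)$, we have
\[
\nabla_h^*(AB)=2XAB+\big(2\nabla_hU-\ii(g|h)\big)AB-A\nabla_hB .
\]
The last term is a null sequence. The second one is in $\cM$, since $\nabla_hU\in\cA$ by Prop.~\ref{hess}.

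For the first term, write $\omega h=\omega^{-1}(\omega^2h)$. By \eqref{exp} the norm $\|\varpi\omega h\|_2$ is bounded. So $X_r=(\e^{\ii rX}-1)/(\ii r)$ belongs to $\cA$, and $X_rAB\in\cM$. By \eqref{field},
\[
|\langle(X-X_r)AB_n,\Phi_n\rangle|\le|r|\,\|XB_n\|\,\|X\Phi_n\|\le C|r| .
\]
Letting $r\to0$ proves the claim.

\medskip
{\it Step 2.} Let $\chi=\chi_R$. By Step 1 and \eqref{lsc},
\[
\lim\nolimits_\cU\cE\big((f_j|\chi G_n)\big)\ge E_*\lim\nolimits_\cU\|(f_j|\chi G_n)\|^2 .
\]
We sum over $j\le N$, using Bessel's inequality on the left and \eqref{R2} on the right. The quantity $\langle\chi G_n,\omega\chi G_n\rangle$ is bounded, so we can let $\delta\to0$ in \eqref{R2}. We obtain
\[
\lim\nolimits_\cU\langle\chi G_n,(H-E_*)\chi G_n\rangle\ge0 .
\]
Since $\tw\ge\frac12$, it follows from \eqref{bochner} and Lemma~\ref{comm} that
\begin{align*}
\tfrac12\lim\nolimits_\cU\|\chi G_n\|^2&\le\lim\nolimits_\cU\langle\chi G_n,(H^{(1)}-E_*)\chi G_n\rangle\\
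&=\lim\nolimits_\cU\langle\chi G_n,\ \chi\nabla(H-E_*)\Phi_n+[\tw,\chi]G_n\rangle\\
&\le\mathsf N(\Phi)\,\mathsf N\big((\hat H-E_*)\Phi\big)+C/R .
\end{align*}
Let $\mathsf n$ be the supremum of $\mathsf N$ on the unit ball of $\mathcal S$. Letting $R\to\infty$ gives $\frac12\mathsf n^2\le\frac14\mathsf n^2$. Hence $\mathsf n=0$.
\end{proof}

\subsection{Localization of eigenvectors}
An eigenvector of definite momentum is spread over the whole circle. We localize it by applying a local energy operator.

\begin{proposition}\label{palm}
Let $Q\ge1$ and $E<\Sigma_Q$. There are $C_0,R_0$, depending on $Q$ and $E$, with the following property. Let $F_n$ be normalized eigenvectors of $H_n$ with charge $Q$, definite momentum and eigenvalues $\mathsf e_n\le E$, defined for $n$ in a set of $\cU$. For $R\ge R_0$ set
\[
G_n=L^{1/2}\nabla F_n,\qquad\Phi_n=\nabla^*(\chi_RG_n).
\]
Then $\Phi$ has finite energy. Its projection $\psi$ on $\cH$ is a non-zero vector of $\cH_Q$, and
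\[
\|\mathbf H^{1/2}\psi\|^2\le(E+C_0/R)\|\psi\|^2 .
\]
\end{proposition}
\begin{proof}
We omit $n$ and write $\chi=\chi_R$, $Y=\chi G$. Since $F$ has definite momentum, $\EE[\overline{G(x)}\cdot G(y)]$ depends only on $x-y$, and $\EE|G(x)|^2=2\mathsf e$. As $\frac12\le\mathsf e\le E$, we have $cR\le\|Y\|^2\le CR$. By \eqref{bochner} and Lemma~\ref{comm},
\begin{equation}\label{quasi}
H^{(1)}Y=\mathsf eY+[\tw,\chi]G,\qquad\|[\tw,\chi]G\|\le CR^{-1/2}.
\end{equation}

Commuting $\nabla$ with $\nabla^*$, and using the symmetry of the Hessian $F''$, we get
\[
\|\Phi\|^2=L\,\EE\iint\chi(x)\chi(y)|F''(x,y)|^2\,\dd x\,\dd y+2\langle Y,\tw Y\rangle .
\]
The first term is non-negative, and it is at most $\|\nabla Y\|^2$ by the Cauchy-Schwarz inequality. Therefore
\[
cR\le\|Y\|^2\le\|\Phi\|^2\le2\langle Y,H^{(1)}Y\rangle\le CR .
\]
The adjoint of \eqref{bochner}, together with \eqref{quasi}, gives
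\[
\cE(\Phi)=\langle\nabla\Phi,H^{(1)}Y\rangle\le E\|\Phi\|^2+CR^{-1/2}\cE(\Phi)^{1/2}.
\]
Since $\|\Phi\|^2\ge cR$, we conclude that
\begin{equation}\label{ray}
\cE(\Phi)\le(E+C_0/R)\|\Phi\|^2 .
\end{equation}

So $\Phi$ is a non-zero vector of $\cK$ with charge $Q$. It is orthogonal to $\cK_\infty$, because $\langle B_n,\Phi_n\rangle=\langle\nabla B_n,Y_n\rangle$ tends to $0$ along $\cU$ for $B\in\cB$. By Prop.~\ref{factor},
\[
\Phi=\psi\otimes1+\psi',\qquad\psi'\in(\cH\ominus\Cx1)\otimes(\cK_\infty\ominus\Cx1).
\]

On the last space, in total charge $Q$, we have $\hat H\ge\Sigma_Q$. Indeed, let the two factors have charges $q$ and $Q-q$. If $0<q<Q$, the energy is at least $E_q+E_{Q-q}$. Otherwise one charge has absolute value at least $Q$ and the other factor contributes at least $\frac12$. Since $E_q$ increases with $q\ge0$, the energy is then at least $E_Q+\frac12$.

By \eqref{lsc} and \eqref{ray},
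\[
\|\mathbf H^{1/2}\psi\|^2+\Sigma_Q\|\psi'\|^2\le(E+C_0/R)\big(\|\psi\|^2+\|\psi'\|^2\big).
\]
The proposition follows if we choose $R_0$ with $E+C_0/R_0<\Sigma_Q$.
\end{proof}

\begin{lemma}\label{count}
Let $Q\ge1$ and $E<\Sigma_Q$. Let $N_n$ be the maximum, over the lattice momenta $p$, of the number of eigenvalues of $H_n$ in $[0,E]$ with charge $Q$ and momentum $p$, counted with multiplicity. Then $\lim_\cU N_n<\infty$.
\end{lemma}
\begin{proof}
Assume the contrary. Let $F_n^l$, $l\le N_n$, be orthonormal eigenvectors as in the statement, with the same momentum, and let $G_n^l=L^{1/2}\nabla F_n^l$.

The number $\EE[\overline{G_n^l(x)}\cdot G_n^{l'}(x)]$ is independent of $x$, so it equals $\langle\nabla F_n^l,\nabla F_n^{l'}\rangle$. Thus for each $x$ the vectors $G_n^l(x)$ are orthogonal, with squared norms at most $2E$.

Let $(g_j)$ be a sequence in $C_0^\infty(\R;\R^2)$ which is dense in $L^2$. By Lemma~\ref{cyclic} and \eqref{gauss}, the vectors $A_j=\e^{\ii(g_j|\varphi)}$ are total in $\cH$. Fix $R=R_0$. The inequalities of Minkowski and Bessel give
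\[
\sum_{l\le N_n}|\langle\nabla A_j,\chi_RG_n^l\rangle|^2\le2E\|g_j\|_1^2\le C_j,
\]
with $C_j>0$ independent of $n$. We can therefore choose $l=l_n$ such that
\[
\sum_{j\ge1}2^{-j}C_j^{-1}|\langle\nabla A_j,\chi_RG_n^{l_n}\rangle|^2\le1/N_n .
\]
The vector $\Phi$ built from $F_n^{l_n}$ is then orthogonal to all the $A_j$, hence to $\cH$. This contradicts Prop.~\ref{palm}.
\end{proof}

\section{Mass spectrum of the model}\label{s5}
In this section we obtain the results announced in the introduction. We recall that $V$ is given by \eqref{V}, that $0<\alpha\le\alpha_0$ and $0<\lambda\le\lambda_0$, and that the theory is the one constructed in Thm.~\ref{os}.

\subsection{Lowest masses}

\begin{theorem}\label{masses}
For $Q\ge1$ one has $M_{-Q}=M_Q=E_Q$ and $M_{Q+1}>M_Q+1$. Moreover
\[
Q+c\lambda\alpha^2Q^{\gamma/2}\le M_Q\le Q+CQ^{3/5},
\]
with $c,C>0$ depending only on $\gamma$ and $\theta$.
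\end{theorem}
\begin{proof}
The equality $M_{-Q}=M_Q$ follows from $O(2)$ invariance. By Prop.~\ref{energies} it suffices to prove that $M_Q=E_Q$. The inequality $M_Q\ge E_Q$ holds because $\cH\subset\cK$.

We first check the usual subadditivity $M_{q+q'}\le M_q+M_{q'}$ for $q,q'\ge1$. Let $A,A'\in\cA$ have charges $q,q'$, and let $x\in\mathbb N$. Then $A\tau_xA'\in\cA$ has charge $q+q'$. By \eqref{cov}, \eqref{prod} and \eqref{transl}, for $t\ge0$,
\[
\lim_{x\to\infty}\|\e^{-t\mathbf H}(A\tau_xA')\|=\|\e^{-t\mathbf H}A\|\,\|\e^{-t\mathbf H}A'\| .
\]
The norm of $\e^{-\mathbf H}$ on $\cH_q$ is $\e^{-M_q}$. Comparing $t=1$ with $t=0$ gives the subadditivity.

We now prove $M_Q\le E_Q$ by induction on $Q$. If $E_Q<\Sigma_Q$, which is the case for $Q=1$, we apply Prop.~\ref{palm} to ground states of charge $Q$, with any $E\in\,]E_Q,\Sigma_Q[$. We get $M_Q\le E+C_0/R$, and we let $R\to\infty$ and then $E\to E_Q$.

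If $E_Q\ge\Sigma_Q$, there is $0<q<Q$ such that
\[
E_Q\ge E_q+E_{Q-q}=M_q+M_{Q-q}\ge M_Q .\qedhere
\]
\end{proof}

\subsection{Discrete spectrum}

\begin{theorem}[HVZ theorem]\label{hvz}
Let $Q\ge1$. The spectrum of $\mathbf M$ on $\mathfrak m_Q$ in $[0,\Sigma_Q[$ consists of eigenvalues of finite multiplicity, which can accumulate only at $\Sigma_Q$.
\end{theorem}
\begin{proof}
Let $0<E<\Sigma_Q$, and let $N=\lim_\cU N_n$ be as in Lemma~\ref{count}. Let $A_j$ now denote the components of charge $Q$ of the exponentials $\e^{\ii(g_j|\varphi)}$. They belong to $\cA$, have mean zero, and are total in $\cH_Q$. In the representation \eqref{wigner}, the vectors $A_j(p)$ are total in $\mathfrak m_Q$ for almost every $p$.

By \eqref{cov} and \eqref{transl}, $|\langle A_i,\tau_x\e^{-tH_n}A_j\rangle|\le C_{ij}\e^{-|x|/2}$. By Thm.~\ref{os} these matrix elements converge as $n\to\infty$. Let $p_n\to p$ be lattice momenta, and let $\Pi_n$ be the projection on momentum $p_n$. Taking Fourier transforms in $x$, we obtain for almost every $p$
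\[
\lim_{n\to\infty}L\,\langle A_i,\Pi_ng(H_n)A_j\rangle=2\pi\big\langle A_i(p),\,g\big((p^2+\mathbf M^2)^{1/2}\big)A_j(p)\big\rangle .
\]
This holds first for $g(y)=\e^{-ty}$ with $t\ge0$ rational. By the Stone-Weierstrass theorem it extends to $g(y)=\max(E-y,0)$.

For this last function, the matrices on the left have rank at most $N$ when $n$ lies in a set of $\cU$. The same is true of their limit. Hence $g((p^2+\mathbf M^2)^{1/2})$ has rank at most $N$ on $\mathfrak m_Q$ for almost every $p$. Letting $p\to0$, we see that the spectral projection of $\mathbf M$ for $[0,E[$ has rank at most $N$.
\end{proof}

\subsection{Existence of Q-balls}

\begin{theorem}\label{main}
There is a constant $C_1$ such that, for every integer $Q_0\ge1$, some charge $Q$ with $Q_0<Q\le C_1Q_0^{5/2}$ has the following properties:
\begin{enumerate}
\item $M_Q$ is an isolated eigenvalue of finite multiplicity of the mass operator in the sector of charge $Q$;
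\item if $r\ge2$, $q_1+\dots+q_r=Q$, and $\mu_i$ belongs to the mass spectrum of $\cH_{q_i}\cap\Omega^\perp$, then $M_Q<\mu_1+\dots+\mu_r$.
\end{enumerate}
In particular the theory has infinitely many stable particles, with unbounded charges and masses.
\end{theorem}
\begin{proof}
By Thm.~\ref{masses},
\[
\mu:=\min_{1\le q\le Q_0}M_q/q\ge1+c\lambda\alpha^2Q_0^{-1},\qquad M_q/q\le1+Cq^{-2/5}.
\]
So there is a smallest $Q\ge1$ with $M_Q/Q<\mu$, and it satisfies $Q_0<Q\le C_1Q_0^{5/2}$. By minimality $M_q\ge\mu q$ for $0<q<Q$. Therefore
\[
M_q+M_{Q-q}\ge\mu Q>M_Q,\qquad0<q<Q .
\]
This means that $M_Q<\Sigma_Q$, and (1) follows from Thm.~\ref{hvz}.

Let us prove (2). If some $q_i\ge Q$, then $\mu_i\ge M_Q$ and the other masses are at least $\frac12$. Otherwise the positive $q_i$ are all smaller than $Q$ and their sum is at least $Q$. In that case $\sum_i\mu_i\ge\mu Q>M_Q$.
\end{proof}

\begin{thebibliography}{NdS}
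\bibitem[AH]{AH} S.~Albeverio, R.~H{\o}egh-Krohn, Uniqueness and the global Markov property for Euclidean fields. The case of trigonometric interactions, Commun. Math. Phys. 68 (1979), 95--128.
\bibitem[BB]{BB} R.~Bauerschmidt, T.~Bodineau, Log-Sobolev inequality for the continuum sine-Gordon model, Comm. Pure Appl. Math. 74 (2021), 2064--2113.
\bibitem[BGL]{BGL} D.~Bakry, I.~Gentil, M.~Ledoux, \emph{Analysis and Geometry of Markov Diffusion Operators}, Springer, 2014.
\bibitem[BK]{BK} D.~Brydges, T.~Kennedy, Mayer expansions and the Hamilton-Jacobi equation, J. Stat. Phys. 48 (1987), 19--49.
\bibitem[BL]{BL} H.~Brascamp, E.~Lieb, On extensions of the Brunn-Minkowski and Pr\'ekopa-Leindler theorems, J. Funct. Anal. 22 (1976), 366--389.
\bibitem[Co]{Co} S.~Coleman, Q-balls, Nucl. Phys. B 262 (1985), 263--283.
\bibitem[DE]{DE} J.~Dimock, J.-P.~Eckmann, Spectral properties and bound-state scattering for weakly coupled $\lambda P(\varphi)_2$ models, Ann. Phys. 103 (1977), 289--314.
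\bibitem[DG]{DG} J.~Derezi\'nski, C.~G\'erard, Spectral and scattering theory of spatially cut-off $P(\varphi)_2$ Hamiltonians, Commun. Math. Phys. 213 (2000), 39--125.
\bibitem[FLS]{FLS} R.~Friedberg, T.~D.~Lee, A.~Sirlin, Class of scalar-field soliton solutions in three space dimensions, Phys. Rev. D 13 (1976), 2739--2761.
\bibitem[FS]{FS} J.~Fr\"ohlich, E.~Seiler, The massive Thirring-Schwinger model (QED$_2$): convergence of perturbation theory and particle structure, Helv. Phys. Acta 49 (1976), 889--924.
\bibitem[GI]{GI} V.~Georgescu, A.~Iftimovici, Localizations at infinity and essential spectrum of quantum Hamiltonians I, Rev. Math. Phys. 18 (2006), 417--483.
\bibitem[GJ1]{GJ1} J.~Glimm, A.~Jaffe, The resummation of one particle lines, Commun. Math. Phys. 67 (1979), 267--293.
\bibitem[GJ2]{GJ2} J.~Glimm, A.~Jaffe, \emph{Quantum Physics. A Functional Integral Point of View}, 2nd ed., Springer, 1987.
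\bibitem[GJS]{GJS} J.~Glimm, A.~Jaffe, T.~Spencer, The Wightman axioms and particle structure in the $P(\varphi)_2$ quantum field model, Ann. of Math. 100 (1974), 585--632.
\bibitem[Gr]{Gr} N.~Graham, Quantum corrections to Q-balls, Phys. Lett. B 513 (2001), 112--118.
\bibitem[HK]{HK} R.~H{\o}egh-Krohn, On the spectrum of the space cut-off $:\!P(\varphi)\!:$ Hamiltonian in two space-time dimensions, Commun. Math. Phys. 21 (1971), 256--260.
\bibitem[HS]{HS} B.~Helffer, J.~Sj\"ostrand, On the correlation for Kac-like models in the convex case, J. Stat. Phys. 74 (1994), 349--409.
\bibitem[KS]{KS} A.~Kusenko, M.~Shaposhnikov, Supersymmetric Q-balls as dark matter, Phys. Lett. B 418 (1998), 46--54.
\bibitem[Li]{Li} P.-L.~Lions, The concentration-compactness principle in the calculus of variations. The locally compact case, part 1, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 1 (1984), 109--145.
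\bibitem[NdS]{NdS} R.~Neves da Silva, Three particle bound states in even $\lambda P(\varphi)_2$ models, Helv. Phys. Acta 54 (1981), 131--190.
\bibitem[OA]{OA} OpenAI, An isolated particle pole for the two-dimensional $O(3)$ spin field, preprint, github.com/openai/math, 2026.
\bibitem[OS]{OS} K.~Osterwalder, R.~Schrader, Axioms for Euclidean Green's functions II, Commun. Math. Phys. 42 (1975), 281--305.
\bibitem[Ro]{Ro} G.~Rosen, Particlelike solutions to nonlinear complex scalar field theories with positive-definite energy densities, J. Math. Phys. 9 (1968), 996--998.
\bibitem[SXZ]{SXZ} Y.-X.~Su, Q.-X.~Xie, S.-Y.~Zhou, Quantum-corrected Q-balls in the Friedberg-Lee-Sirlin model, arXiv:2605.25243.
\bibitem[SZ]{SZ} T.~Spencer, F.~Zirilli, Scattering states and bound states in $\lambda P(\phi)_2$, Commun. Math. Phys. 49 (1976), 1--16.
\bibitem[TW]{TW} A.~Tranberg, D.~Weir, On the quantum stability of Q-balls, arXiv:1310.7487.
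\bibitem[Zh]{Zh} S.-Y.~Zhou, Non-topological solitons and quasi-solitons, arXiv:2411.16604.
\end{thebibliography}
\end{document}
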